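\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bt}{\mathbf{t}}
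\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bga}{\boldsymbol{\gamma}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
\newcommand{\major}{\mathfrak{M}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dens}{dens}

\begin{document}

\title[Complete intersections of low partial degree]{Rational points on
complete intersections of low partial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture for non-singular complete
intersections in products of projective spaces, together with a version
of Birch's theorem. When the partial degrees are bounded, the number of
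variables required is polynomial in the total degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F_1,\ldots,F_R$ be forms of degree at most $D$, with integer
coefficients. The circle method counts their common zeros once there are
enough variables, and the basic problem is to decide how many are
enough. The known general answers are exponential in $D$. Our aim is to
show that the exponential factor need only involve the degree in one
block of the variables.

For forms of equal degree, Birch \cite{birch} requires a certain
singular locus to have codimension greater than $R(R+1)(D-1)2^{D-1}$.
Browning, Dietmann and Heath-Brown \cite{BDH} adapted his method to a
cubic and a quadratic form. They treated non-singular intersections in
$29$ variables, a figure recently reduced to $28$ by Molla \cite{molla}.
Arbitrary differing degrees were handled by Browning and Heath-Brown
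\cite{BHB}. Birch's bound for one form has been sharpened by Browning and
Prendiville \cite{BP} and by Diao and Wurzinger \cite{DW1,DW2}. In all
of this work one differences until the forms are essentially
multilinear, at the cost of a factor of order $2^D$. Over rational
function fields with a large constant field, Hase-Liu \cite{HL} has
shown that quadratically many variables suffice for a smooth
hypersurface. His argument rests on bounds for complete sums over finite
fields, and does not apply over $\QQ$.

The natural place to look for forms of large degree and small partial
degrees is a product of projective spaces. Let
$\x=(\x_1,\ldots,\x_k)$, where the block $\x_j$ has $n_j$ variables, and
suppose that $F_\nu$ is homogeneous of degree $d_{\nu j}\geq 1$ in
$\x_j$. The multidegrees of the forms need not agree. We write
\[
D=\max_\nu\sum_j d_{\nu j},\qquad E=\max_{\nu,j}d_{\nu j},\qquad
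\kappa_j=n_j-\sum_\nu d_{\nu j}.
\]
The forms cut out a variety
$X\subset\PP^{n_1-1}\times\cdots\times\PP^{n_k-1}$, which we call a
\emph{non-singular complete intersection} if their Jacobian matrix has
rank $R$ at each of its geometric points. The anticanonical height of a
rational point is $\prod_j|\x_j|^{\kappa_j}$, where the $\x_j$ are taken
to be primitive integer vectors. For an open subset $U\subset X$, let
$N_U(B)$ be the number of points of $U(\QQ)$ with height at most $B$.
Our first result confirms the conjectures of Manin \cite{FMT} and Peyre
\cite{peyre} for this counting function.

\begin{theorem}\label{t:manin}
Let $X$ be a non-singular complete intersection as above, with
\[
\min_j n_j\geq 2^{E+21}R^2D^5.
\]
Then there is a dense open subset $U\subset X$ such that
\[
N_U(B)=(c_X+o(1))B(\log B)^{k-1},
\]
as $B\to\infty$, where $c_X$ is Peyre's constant. One has $c_X>0$ if $X$
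has points in every completion of $\QQ$.
\end{theorem}

The closest earlier work is that of Schindler \cite{sch1,sch2}, who
treats forms of equal bidegree when $k=2$. For a smooth hypersurface of
bidegree $(d_1,d_2)$, with $d_1,d_2\geq2$, she requires
\[
\min(n_1,n_2)>1+3\cdot 2^{d_1+d_2}d_1d_2.
\]
Mignot \cite{mignot} has extended her method to hypersurfaces in toric
varieties, again under a hypothesis that is exponential in the total
degree. Blomer and Br\"udern \cite{BB} need far fewer variables, but
their equations are diagonal. In Schindler's setting Theorem
\ref{t:manin} replaces $2^{d_1+d_2}$ by $2^{\max(d_1,d_2)}$, up to a
polynomial factor, and the gain increases with $k$. Thus every smooth
hypersurface of multidegree $(2,\ldots,2)$ in $(\PP^{n-1})^k$ is covered
once $n\geq2^{28}k^5$, whereas complete differencing costs a factor of
order $4^k$. For the non-singular intersection of hypersurfaces of
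multidegrees $(2,\ldots,2)$ and $(3,\ldots,3)$ it is enough that
$n\geq 2^{34}k^5$.

If all the variables have the same size then only one block needs to
have low degree, and the forms need not be multihomogeneous. Let
$F_1,\ldots,F_R$ be forms in $N$ variables $\x=(\y,\z)$, of degrees
$d_1,\ldots,d_R\leq D$. Let $F_\nu^*$ be the part of $F_\nu$ with
highest degree in $\y$, and let $V^*\subset\Aff^N$ be the locus
\begin{equation}\label{eq:V*}
\rank\big(\nabla_{\y}F_\nu^*(\x)\big)_{1\leq\nu\leq R}<R.
\end{equation}
We take $\dim V^*=0$ if $V^*$ is empty.

\begin{theorem}\label{t:birch}
Suppose that each $F_\nu$ has degree between $1$ and $E$ in $\y$, and
that
\[
N-\dim V^*\geq 2^{E+21}R^2D^5.
\]
Then for any smooth compactly supported function $\omega$ on $\RR^N$ we
have
\[
\sum_{\substack{\x\in\ZZ^N\\ F_1(\x)=\cdots=F_R(\x)=0}}\omega(\x/P)
=\big(\mathfrak{S}\,\mathfrak{I}(\omega)+o(1)\big)P^{N-d_1-\cdots-d_R},
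\]
as $P\to\infty$. The singular series $\mathfrak{S}$ and the singular
integral $\mathfrak{I}(\omega)$ converge absolutely. They are positive if
there are non-singular zeros over every $\QQ_p$, and if $\omega$ is
non-negative and is positive at a non-singular real zero.
\end{theorem}

For example, Lemma \ref{l:codim} shows that the theorem applies to any
smooth hypersurface of bidegree $(2,D-2)$ in
$\PP^{n-1}\times\PP^{n-1}$ with $n>2^{23}D^5$. It continues to apply
after adding an arbitrary form of degree $D$ which has degree at most
$1$ in the first block.

We should be clear about what is not achieved. A single non-singular
form has degree at least $D-1$ in every block. Our results therefore do
not improve Birch's theorem for smooth hypersurfaces in projective
space, where a polynomial bound remains open. We obtain no power saving
in the error terms, and the constant $2^{21}$ means that the gain only
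appears for large $D$. Finally, what is new is the asymptotic formula,
since mere existence of rational points can also be approached by
fibring over the other blocks.

Both theorems depend on a counting estimate which takes the place of the
remaining differencing steps. B\'ezout's theorem bounds the number of
solutions to polynomial equations over a field, and it is insensitive to
terms of lower degree. We need a similar statement modulo $1$, in which
the terms of lower degree have arbitrary real coefficients. Put
\begin{equation}\label{eq:sigma}
\sigma=36D\log(37D).
\end{equation}

\begin{theorem}\label{t:bezout}
Let $H\in\NN$ and let $p$ be a prime with $H<p\leq2H$. Let
$G_1,\ldots,G_m\in\ZZ[t_1,\ldots,t_M]$ be forms of degree $s\leq D$,
whose common zero locus over $\overline{\FF}_p$ has codimension at least
$r$, for an integer $r\geq\sigma$. Let $g_1,\ldots,g_m$ be real
polynomials of degree less than $s$. Then the number of
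$\bt\in\ZZ^M\cap[0,H)^M$ such that
\[
\left\|\frac{G_l(\bt)}{p}+g_l(\bt)\right\|\leq H^{-18D\sigma},
\qquad(1\leq l\leq m),
\]
is $O(H^{M-r/\sigma})$. The implied constant depends only on $M$, $m$
and $D$.
\end{theorem}

The point is that the saving is proportional to $r$, and that the loss
is polynomial in the degree. The proof compares two estimates for a
Hilbert function. The idea of replacing a function by one of lower
degree, on the set where the two agree, is that of Smolensky
\cite{smolensky}. It has recently been used by Chattopadhyay et al.\
\cite{CHLLTV} to remove a factor $2^D$ from correlation bounds over
fields. The passage from a small Hilbert function to a small set is in
the spirit of Nie and Wang \cite{NW}. In our problem the two functions
live in different characteristics, and we connect them by a determinant
argument of the type introduced by Bombieri and Pila \cite{BoP}.

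\begin{notation}
We write $e(\alpha)=e^{2\pi i\alpha}$. For a real vector $\x$, the
maximum norm is $|\x|$ and the distance to the nearest integer vector is
$\|\x\|$. For a multi-index $\ba$ we use $|\ba|$ for the sum of the
entries. Implied constants may depend on the forms $F_\nu$ and on the
weight $\omega$, but never on the ranges $P_j$, on $\bal$ or on $H$.
\end{notation}

\section{Overview of the paper}\label{s:overview}

We treat Theorems \ref{t:manin} and \ref{t:birch} together, and so we
distinguish two cases.

In \emph{Case I} we are in the setting of Theorem \ref{t:manin}, and we
are given real numbers $P_1,\ldots,P_k\geq1$, of which $P_1$ is the
largest. We write $\y=\x_1$, $\z=(\x_2,\ldots,\x_k)$, $N=\sum n_j$ and
$F_\nu^*=F_\nu$. We restrict $\z$ to a dense open set $\cZ$, defined in
Section \ref{s:geom}.

In \emph{Case II} we are in the setting of Theorem \ref{t:birch}. We
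take $k=2$, $\x_1=\y$, $\x_2=\z$ and $P_1=P_2$, and $\cZ$ is the whole
space. We write $n_j$ for the number of variables in $\x_j$, and
$(d_{\nu1},d_{\nu2})$ for the bidegree of $F_\nu^*$.

In either case we put
\[
P=P_1,\qquad \cP=\prod_jP_j^{n_j},\qquad
T_\nu=\prod_jP_j^{d_{\nu j}},\qquad T=\prod_\nu T_\nu.
\]
Then $T\leq P^{DR}$ and $F_\nu(P_1\x_1,\ldots,P_k\x_k)=T_\nu F_\nu(\x)$.
Except in Section \ref{s:poly}, we take
\begin{equation}\label{eq:r}
r=1600000\cdot2^ER^2D^5.
\end{equation}

Fix a smooth compactly supported function $\omega$ on $\RR^N$, write
$\bF=(F_1,\ldots,F_R)$, and define
\[
S(\bal)=\sum_{\substack{\x\in\ZZ^N\\ \z\in\cZ}}
\omega\Big(\frac{\x_1}{P_1},\ldots,\frac{\x_k}{P_k}\Big)
e(\bal\cdot\bF(\x)).
\]
The weighted number of zeros is $N_\omega=\int S(\bal)\dd\bal$, the
integral being over $(\RR/\ZZ)^R$. For $\Delta\geq1$ the major arcs
$\major(\Delta)$ consist of those $\bal$ for which there is a positive
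integer $q\leq\Delta$ with
\[
\|q\alpha_\nu\|\leq\Delta/T_\nu,\qquad(1\leq\nu\leq R).
\]
Their complement is $\minor(\Delta)$. Clearly
\begin{equation}\label{eq:meas}
\meas\major(\Delta)\ll\Delta^{R+1}/T.
\end{equation}
Our main task is to prove that
\begin{equation}\label{eq:minor}
\int_{\minor(\Delta)}|S(\bal)|\dd\bal\ll\frac{\cP}{T\Delta},
\qquad(1\leq\Delta\leq P),
\end{equation}
however unequal the $P_j$ may be.

Section \ref{s:geom} contains the geometry that we need. In Section
\ref{s:weyl} we difference in $\y$ alone. This shows that if $S(\bal)$ is
large then a certain vector of polynomials is often close to
$\ZZ^{n_1}$. These polynomials may still have degree $D-1$, and they are
handled by Theorem \ref{t:bezout}, which is proved in Section
\ref{s:poly}.

To apply that theorem we need leading coefficients with denominator $p$.
In Section \ref{s:minor} we arrange this, unless $\bal$ lies on a major
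arc, by passing to short arithmetic progressions. Their length $H$ is a
small power of $\Delta$, and any block with $P_j<H$ is held fixed. We
lose all control over the terms of lower degree in the process, which is
why Theorem \ref{t:bezout} must allow them to be arbitrary. The major
arcs are treated in Section \ref{s:major}, where Theorem \ref{t:birch}
is deduced. Theorem \ref{t:manin} follows in Section \ref{s:manin}.

\section{Geometric preliminaries}\label{s:geom}

We begin with Case I. Here $X$ is the zero locus of a section of an
ample vector bundle. Sommese's form of the Lefschetz theorem
\cite[Theorem 7.1.1]{laz} shows that $X$ has the same integral
cohomology as the ambient space in degrees less than $\dim X$. In
particular $X$ is geometrically irreducible.

For a proper subset $J\subset\{1,\ldots,k\}$, let $\pi_J$ be the
projection from $X$ to $\prod_{j\in J}\PP^{n_j-1}$. It is surjective,
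since every $n_j$ exceeds $R$. We say that a tuple
$\x_J=(\x_j)_{j\in J}$ of non-zero vectors is \emph{good} if the fibre
above it is a non-singular complete intersection in the product of the
remaining spaces. This holds precisely when $\pi_J$ is smooth along the
fibre. By generic smoothness and properness, the good tuples form a
dense open set. The empty tuple is good.

We let $U\subset X$ be the set of points for which $\x_J$ is good for
every proper subset $J$. We let $\cZ$ be the set of $\z$ for which
$\x_J$ is good for every $J\subset\{2,\ldots,k\}$. Both sets are open
and dense.

The following result is proved by a relative version of the usual
argument that the Gauss map of a smooth complete intersection is finite.
For hypersurfaces with $k=2$, compare Schindler \cite[\S2]{sch2}.

\begin{lemma}\label{l:codim}
Let $X\subset\prod_j\PP^{n_j-1}$ be a non-singular complete
intersection of $R$ multihomogeneous forms, with all partial degrees
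positive. Then the locus \eqref{eq:V*}, with $\y=\x_1$, has codimension
at least $\min_jn_j-R$.
\end{lemma}

\begin{proof}
A component of $V^*$ on which some $\x_j$ vanishes has codimension at
least $n_j$. The other components correspond to a closed set
$Y\subset\PP^{n_1-1}\times B$, where $B=\prod_{j\geq2}\PP^{n_j-1}$. It is
enough to show that $\dim Y<\dim B+R$. The hypersurfaces $F_\nu=0$ are
ample, so that this will follow if $\dim(Y\cap X)<\dim B$. Here the
empty set has dimension $-1$.

Let $\Pi\to X$ be the bundle of lines in the conormal bundle of $X$. The
normal bundle is a sum of ample line bundles, and so
$\mathcal{O}_\Pi(1)$ is ample. Let $Z\subset\Pi$ be the closed set of
conormal directions which vanish on the tangent space to the factor
$\PP^{n_1-1}$. Then $Z$ maps onto $Y\cap X$. Each such direction is the
pull-back of a cotangent direction $\xi$ on $B$, and this defines a
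morphism $\varphi$ from $Z$ to the bundle of lines in $T^*B$. We have
$\varphi^*\mathcal{O}(1)=\mathcal{O}_\Pi(1)|_Z$, which is ample. Hence
$\varphi$ has finite fibres.

Let $Z'$ be an irreducible component of $Z$, and let $B'$ be its image
in $B$. At a general point of $Z'$ the differential of $Z'\to B'$ is
surjective, since we are in characteristic zero. It factors through the
tangent space to $X$, whose image is annihilated by $\xi$. Thus $\xi$ is
conormal to $B'$. The conormal directions to the smooth locus of $B'$
form a set of dimension at most $\dim B-1$. It follows that
$\dim Z'<\dim B$, as required.
\end{proof}

For $J\subset\{2,\ldots,k\}$ let $V^*(\x_J)$ be the fibre of $V^*$ above
$\x_J$, viewed in the affine space of the remaining variables. In
Case~I, if $\x_J$ is good, we may apply Lemma \ref{l:codim} to the fibre
of $\pi_J$. This shows that $V^*(\x_J)$ has codimension at least
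$\min n_j-R\geq r$. In Case II we shall only use $J=\emptyset$, for
which the same bound holds by hypothesis. We must preserve this property
modulo a prime of prescribed size.

\begin{lemma}\label{l:prime}
Let $H$ be sufficiently large. In Case I let $\x_J$ be a good integral
tuple with $|\x_J|\ll H$, and in Case II let $J=\emptyset$. Then there
is a prime $p\in(H,2H]$ such that $V^*(\x_J)$ has codimension at least
$r$ over $\overline{\FF}_p$.
\end{lemma}

\begin{proof}
Suppose that there are $N'$ remaining variables, so that $N'\geq r$. The
minors defining $V^*(\x_J)$ are homogeneous in these variables. They
define a closed subscheme of $\PP^{N'-1}$ over $\ZZ[\x_J]$, where for the
moment $\x_J$ is indeterminate. The locus over which the fibre has
dimension at least $N'-r$ is closed, and so is defined by finitely many
fixed polynomials with integer coefficients. One of these is non-zero at
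our tuple. Its value is $O(H^{O(1)})$ and hence has $O(1)$ prime factors
exceeding $H$. Any other prime in $(H,2H]$ will do.
\end{proof}

\section{Weyl differencing}\label{s:weyl}

We shall find rational approximations to the $\alpha_\nu$ a few at a
time. Let $H$ be a large integer, let $I$ be a proper subset of
$\{1,\ldots,R\}$, and suppose that we already have $q\in\NN$ and
$\Delta$ with
\begin{equation}\label{eq:known}
q\leq\Delta\leq P/H,\qquad
\|q\alpha_\nu\|\leq\Delta/T_\nu\quad(\nu\in I).
\end{equation}
The forms indexed by $I$ will be removed by differencing with short
multiples of $q$. This device comes from \cite[\S4]{BDH} and \cite{BHB}.

Put
\[
f=\max_{\nu\notin I}d_{\nu1},\qquad
I_1=\{\nu\notin I:\ d_{\nu1}=f\},
\]
and set $Y_1=P/\Delta$ and $Y_2=\cdots=Y_f=P$. Let $\partial_{\h}$ denote
differentiation with respect to $\y$ in the direction $\h$. For
$\nu\in I_1$ the vector
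\[
\bGa_\nu(\h_1,\ldots,\h_{f-1};\z)
=\partial_{\h_1}\cdots\partial_{\h_{f-1}}\nabla_{\y}F_\nu^*(\y,\z)
\]
is independent of $\y$. We write
\[
\bga=\bga(\h_1,\ldots,\h_{f-1};\z)=q\sum_{\nu\in I_1}\alpha_\nu\bGa_\nu .
\]

Fix $\z$, with $|\x_j|\ll P_j$ for $j\geq 2$, and let
$S_{\z}=\sum_{\y}\phi(\y)$ be the corresponding part of $S(\bal)$. For
$\nu\in I$ we write $\alpha_\nu=a_\nu/q+\theta_\nu$, with
$|\theta_\nu|\leq\Delta/(qT_\nu)$, and we put
\[
\psi(\y)=\sum_{\nu\in I}\theta_\nu F_\nu(\y,\z).
\]
For $|\y|\ll P$, the derivatives of $\psi$ of order $i$ are
$O(\Delta q^{-1}P^{-i})$.

We shall use the following consequence of repeated summation by parts.
Let $w$ be supported in a cube of side $O(Z)$, with derivatives of order
$i$ that are $O_i(Y^{-i})$ for all $i\geq0$, where $Y,Z\geq1$. Then
\begin{equation}\label{eq:parts}
\sum_{\y\in\ZZ^{n_1}}w(\y)e(\bga\cdot\y)\ll Z^{n_1}H^{-r},
\qquad\text{unless }\|\bga\|\leq H/Y.
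\end{equation}

Suppose first that $f=1$, and write $\y=\y_0+q\y'$ with $\y_0$ running
modulo $q$. The phase is then $\psi(\y_0+q\y')+\bga\cdot\y'$ modulo $1$,
up to a term independent of $\y'$. We absorb $e(\psi)$ into the weight
and apply \eqref{eq:parts} with $Z=P/q$ and $Y=Y_1$. This gives
$S_{\z}\ll P^{n_1}H^{-r}$, unless $\|\bga\|\leq H/Y_1$.

Now suppose that $f\geq2$. Since $qY_1\leq P$, van der Corput's
inequality yields
\[
\left|\frac{S_{\z}}{P^{n_1}}\right|^2\ll
\frac1{Y_1^{n_1}}\sum_{|\h_1|<Y_1}
\left|\frac1{P^{n_1}}\sum_{\y}\phi(\y+q\h_1)\overline{\phi(\y)}\right|.
\]
The fractions $a_\nu/q$ make no contribution to the inner sum. The
derivatives of $\psi(\y+q\h_1)-\psi(\y)$ of order $i$ are $O(P^{-i})$,
so that this term can be absorbed into the weight. What remains of the
phase is a polynomial in $\y$ of degree at most $f-1$, whose part of
degree $f-1$ is
\[
q\sum_{\nu\in I_1}\alpha_\nu\,\partial_{\h_1}F_\nu^*(\y,\z).
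\]
We now perform $f-2$ ordinary Weyl differencing steps, with shifts
$\h_2,\ldots,\h_{f-1}$ of size $O(P)$. The phase becomes $\bga\cdot\y$
plus a constant, and \eqref{eq:parts} applies with $Y=Z=P$.

In both cases we conclude that $|S_{\z}/P^{n_1}|^{2^{f-1}}$ is bounded
by a constant multiple of $H^{-r}$ plus the proportion of shifts for
which $\|\bga\|\leq H/Y_f$. Let $\cA$ be the set of integral tuples
$(\h_1,\ldots,\h_{f-1},\z)$ with
\[
|\h_i|\ll Y_i,\qquad |\x_j|\ll P_j\ \ (j\geq2),\qquad \z\in\cZ,\qquad
\|\bga\|\leq H/Y_f,
\]
for suitable implied constants. We define its density to be
\[
\dens(\cA)=\#\cA\cdot\prod_{i<f}Y_i^{-n_1}\prod_{j\geq2}P_j^{-n_j}.
\]
We sum over $\z$ using H\"older's inequality. Since $f\leq E$ and
$S(\bal)\ll\cP$, we arrive at the following bound.

\begin{lemma}\label{l:weyl}
If \eqref{eq:known} holds then
\[
\big(|S(\bal)|/\cP\big)^{2^{E-1}}\ll\dens(\cA)+H^{-r}.
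\]
\end{lemma}

\section{The polynomial method}\label{s:poly}

In this section we prove Theorem \ref{t:bezout}, and all implied
constants depend only on $M$, $m$ and $D$. We may assume that $H$ is
large. If $s=0$ then the $g_l$ vanish and some $G_l$ is a constant
coprime to $p$, so that there are no solutions. We therefore take
$s\geq1$, in which case $r\leq\min(M,m)$.

We first reduce to the case $M=m=r$. Let $A$ be an $M\times r$ matrix
and $B$ an $r\times m$ matrix, and consider the $r$ forms $B\bG(A\bt')$
in $r$ variables $\bt'$. For general $A$ and $B$ over
$\overline{\FF}_p$ they have no non-trivial common zero. Their resultant
is therefore a non-zero polynomial over $\FF_p$, of degree $O(1)$ in the
entries of $A$ and $B$. Hence it is non-zero modulo $p$ for some integer
matrices with entries $O(1)$, and we fix such a choice.

If $\bt$ is a solution and $\bt'\in\ZZ^r\cap[0,H)^r$, then
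$\bt_0=\bt-A\bt'$ takes one of $O(H^M)$ values. It is thus enough to
show that for each $\bt_0$ there are $O(H^{r-r/\sigma})$ vectors $\bt'$
for which $\bt_0+A\bt'$ is a solution. The difference
$\bG(\bt_0+A\bt')-\bG(A\bt')$ has degree less than $s$ in $\bt'$, and can
be included in $\bg$.

After multiplying by $B$ and changing notation, we have forms
$G_1,\ldots,G_r$ in $r$ variables with no non-trivial common zero over
$\overline{\FF}_p$. We also have a set $\cS\subset\ZZ^r\cap[0,H)^r$ on
which
\[
\|\bG(\bt)/p+\bg(\bt)\|\ll H^{-18D\sigma},
\]
and we must prove that $\#\cS\ll H^{r-r/\sigma}$. We may suppose that the
coefficients of $\bg$ lie in $[0,1)$.

For $\bt\in\cS$ let $\bv$ be the integer vector nearest to
$\bG(\bt)/p+\bg(\bt)$, and put $\bu=\bu(\bt)=p\bv-\bG(\bt)$. This integer
vector has two descriptions, namely
\begin{equation}\label{eq:two}
\bu\equiv-\bG(\bt)\pmod p
\qquad\text{and}\qquad
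\bu=p\,\bg(\bt)+\bth,
\end{equation}
where $|p\,\bg(\bt)|\ll H^s$ and $\bth=\bth(\bt)$ satisfies
$|\bth|\ll H^{1-18D\sigma}$. So $\bu$ behaves like a polynomial of degree
$s$ modulo $p$, but like one of degree $s-1$ over $\RR$.

Set
\[
L=8Dr,\qquad \tau=\lfloor r/\sigma\rfloor,\qquad
\beta=\binom{L+r}{r},
\]
and note that $\beta\geq(8D)^r$. Let $h$ be the dimension of the space of
functions $\cS\to\FF_p$ given by polynomials of degree at most $L$. The
trivial bound is $h\leq\beta$.

\begin{lemma}\label{l:hilbert}
We have $h\leq3\beta\exp(-r/(18D))$.
\end{lemma}

\begin{proof}
The forms $G_1,\ldots,G_r$ are a regular sequence modulo $p$, so that
$\FF_p[\bt]/(G_1,\ldots,G_r)$ has a basis of $s^r$ monomials. By
induction on the degree, the polynomials of degree at most $L$ are
spanned by the products $\bt^{\ba}\bG^{\bb}$ in which $\bt^{\ba}$ is a
basis monomial and $|\ba|+s|\bb|\leq L$. The number of these products
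with $|\bb|<r$ is at most
\[
s^r\binom{2r}{r}\leq(4D)^r\leq2^{-r}\beta.
\]

By \eqref{eq:two} the other products agree on $\cS$ with
$\pm\bt^{\ba}\bu^{\bb}$ modulo $p$. Let $\mathbf{M}$ be the integer
matrix with entries $\bt^{\ba}\bu(\bt)^{\bb}$, whose rows are indexed by
$\bt\in\cS$ and whose columns are indexed by these products. The rank of
$\mathbf{M}$ modulo $p$ is at most its rank over $\RR$, and so
\begin{equation}\label{eq:h}
h\leq2^{-r}\beta+\rank_{\RR}\mathbf{M}.
\end{equation}

We expand $\bt^{\ba}(p\,\bg(\bt)+\bth)^{\bb}$ in powers $\bth^{\bc}$ and
write $\mathbf{M}=\mathbf{M}_0+\mathbf{M}_1$, where $\mathbf{M}_0$
collects the terms with $|\bc|\leq\tau$. Since $|\bb|\geq r$, we have
\[
|\ba|+(s-1)|\bb|\leq L-r.
\]
Each column of $\mathbf{M}_0$ is therefore a real linear combination of
the functions $\bt^{\ba'}\bth^{\bc}$ with $|\ba'|\leq L-r$ and
$|\bc|\leq\tau$. Hence $\mathbf{M}_0$ has rank at most
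\[
\rho=\binom{L}{r}\binom{\tau+r}{r}.
\]
The entries of $\mathbf{M}_0$ are $O(H^L)$. Those of $\mathbf{M}_1$ are
$O(H^{-L-1})$, because
\[
(18D\sigma-1)(\tau+1)>17Dr\geq2L+1.
\]
Expand a $2\rho\times2\rho$ minor of $\mathbf{M}$ by linearity in the
columns. Every non-zero term has at least $\rho$ columns from
$\mathbf{M}_1$, so that the minor is $O(H^{-\rho})$. As it is an integer,
it vanishes when $H$ is large. Thus $\rank_{\RR}\mathbf{M}<2\rho$.

It remains to estimate $\rho$. We have
\[
\binom Lr=\beta\prod_{j=1}^r\Big(1-\frac r{L+j}\Big)
\leq\beta\exp\Big(-\frac r{9D}\Big).
\]
For $0<x<1$ the number of $\bc$ with $|\bc|\leq\tau$ is at most
$\sum_{\bc}x^{|\bc|-\tau}=x^{-\tau}(1-x)^{-r}$. We take $x=1/(37D)$. By
\eqref{eq:sigma},
\begin{equation}\label{eq:tau}
(37D)^\tau\leq\exp\Big(\frac r{36D}\Big),
\end{equation}
and $(1-x)^{-r}$ satisfies the same bound. Hence
$\rho\leq\beta\exp(-r/(18D))$, and the lemma follows from \eqref{eq:h}.
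\end{proof}

We can now bound $\#\cS$. Since $p>H$ we may view $\cS$ as a subset of
$\FF_p^r$. Fix a monomial ordering, and call a monomial \emph{standard}
if it is not the leading monomial of a polynomial vanishing on $\cS$.
The standard monomials form a basis for the functions on $\cS$, so that
there are $\#\cS$ of them. Any divisor of a standard monomial is
standard. Moreover all exponents in a standard monomial are less than
$H$, since $\prod_{0\leq j<H}(t_i-j)$ vanishes on $\cS$.

Suppose that some standard monomial has $r-\tau$ exponents which are at
least $L$. Then every monomial of degree at most $L$ in the
corresponding variables is standard. Since $\tau\leq r/2$, it follows
from \eqref{eq:tau} that
\[
h\geq\binom{L+r-\tau}{r-\tau}
=\beta\prod_{r-\tau<j\leq r}\frac j{L+j}
\geq\frac{\beta}{(17D)^{\tau}}\geq\beta\exp\Big(-\frac r{36D}\Big).
\]
Lemma \ref{l:hilbert} then gives $\exp(r/(36D))\leq3$, which is false
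for $r\geq\sigma$. So every standard monomial has at least $\tau+1$
exponents less than $L$. Hence
\[
\#\cS\ll H^{r-\tau-1}\leq H^{r-r/\sigma},
\]
and Theorem \ref{t:bezout} is proved.

\section{Minor arc contribution}\label{s:minor}

We return to the notation of Sections \ref{s:overview}--\ref{s:weyl},
with $r$ given by \eqref{eq:r}. Let $H$ be a large integer and put
\begin{equation}\label{eq:W}
K=\lceil18D\sigma\rceil+D\leq19D\sigma,\qquad W=H^K.
\end{equation}
Our first lemma says that a real vector either has a good rational
approximation, or can be rescaled to lie near a point of exact order $p$.

\begin{lemma}\label{l:dioph}
Let $p\leq2H$ be prime, and let $\xi_1,\ldots,\xi_m\in\RR$ with
$1\leq m\leq R$. For $0\leq i\leq i_0$ let
$\mu_1^{(i)},\ldots,\mu_m^{(i)}$ be positive integers, with
$\mu_\nu^{(0)}=1$, such that each ratio $\mu_\nu^{(i+1)}/\mu_\nu^{(i)}$
is an integer not exceeding $2^D$. Then one of the following holds.
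\begin{itemize}
\item[(i)] There are an index $i$, a positive integer $\ell\ll W^m$ and a
vector $\bb\in\ZZ^m$, not divisible by $p$, such that
\[
\big|\ell\mu_\nu^{(i)}\xi_\nu-b_\nu/p\big|\ll W^{-1},
\qquad(1\leq\nu\leq m).
\]
\item[(ii)] There is a positive integer $q_0\leq W^m$ such that
\[
\|q_0\xi_\nu\|\leq W^{m-1}/\mu_\nu^{(i_0)},\qquad(1\leq\nu\leq m).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For each $i$, Dirichlet's theorem provides integers $q_i$ and $a_{i\nu}$
with
\[
1\leq q_i\leq W^m,\qquad
|q_i\mu_\nu^{(i)}\xi_\nu-a_{i\nu}|\leq W^{-1}.
\]
Suppose that the vector with entries $a_{i\nu}/(q_i\mu_\nu^{(i)})$ is the
same for all $i$. Comparing $i=0$ with $i=i_0$ gives
\[
|q_0\xi_\nu-a_{0\nu}|\leq\frac{q_0}{Wq_{i_0}\mu_\nu^{(i_0)}},
\]
and (ii) follows.

Otherwise this vector changes between $i-1$ and $i$, for some $i$. The
integer vectors
\[
\big(q_{i-1},\,(a_{i-1,\nu}\,\mu_\nu^{(i)}/\mu_\nu^{(i-1)})_\nu\big)
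\qquad\text{and}\qquad
\big(q_i,\,(a_{i\nu})_\nu\big)
\]
are then linearly independent. Both lie in the convex body
\[
\mathcal{K}=\big\{(x_0,\ldots,x_m):\ |x_0|\leq W^m,\
|x_0\mu_\nu^{(i)}\xi_\nu-x_\nu|\leq2^D/W\big\}.
\]
The lattice of all integer points in the plane that they span therefore
has a basis $\bv_1,\bv_2$ lying in $2\mathcal{K}$. These two vectors are
independent modulo $p$. Choose integers $c_1,c_2\in[0,p)$, not both
zero, such that the first coordinate of $c_1\bv_1+c_2\bv_2$ is divisible
by $p$. We may write this combination as $(p\ell,\bb)$, and then $\bb$ is
not divisible by $p$. It lies in $4p\mathcal{K}$, which gives the
inequalities in (i). If $\ell$ were zero we would have $|\bb|\ll p/W$,
forcing $\bb=\mathbf{0}$. Hence we may take $\ell>0$, after changing
signs if necessary.
\end{proof}

We now combine this with Lemma \ref{l:weyl} and Theorem \ref{t:bezout}.

\begin{lemma}\label{l:step}
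Let $H$ be sufficiently large, with $W^{3R}\leq P$. Then either
$\bal\in\major(W^{3R})$ or
\begin{equation}\label{eq:saving}
S(\bal)\ll\cP H^{-r/(2^{E-1}\sigma)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that we have a proper subset $I\subset\{1,\ldots,R\}$ and
$q\in\NN$ satisfying
\begin{equation}\label{eq:ind}
q\leq\Delta,\qquad\|q\alpha_\nu\|\leq\Delta/T_\nu\quad(\nu\in I),
\qquad\text{where }\Delta=W^{3\#I}.
\end{equation}
This is true for $I=\emptyset$ and $q=1$. We shall show that either
\eqref{eq:saving} holds, or \eqref{eq:ind} holds for a strictly larger
set. This will prove the lemma. Since $\Delta\leq P/W^3$, the work of
Section \ref{s:weyl} applies. By Lemma \ref{l:weyl} the bound
\eqref{eq:saving} will follow if $\dens(\cA)\ll H^{-r/\sigma}$. In
particular we may assume that $\cA$ is non-empty.

We begin by fixing the short variables. Let $J=\{j:P_j<H\}$, which does
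not contain $1$ and is empty in Case II. We can choose $\x_J$ so that
the corresponding slice $\cA'$ of $\cA$ has density $\gg\dens(\cA)$ in
the remaining variables. In Case I this tuple is good, because
$\z\in\cZ$. Let $p$ be the prime supplied by Lemma \ref{l:prime}.

The remaining variables are the blocks $\h_1,\ldots,\h_{f-1}$, together
with the $\x_j$ for $j\geq2$ and $j\notin J$. We rename these blocks
$\bu=(\bu_1,\ldots,\bu_{k'})$, containing $M$ variables in all, and we
write $Z_1,\ldots,Z_{k'}$ for their ranges $Y_i$ or $P_j$. Every $Z_i$
is at least $H$. For $\nu\in I_1$ the vector $\bGa_\nu(\bu)$ is
homogeneous in each block $\bu_i$, of degree $\delta_{\nu i}$ say. Its
total degree in $\bu$ and $\x_J$ is at most $D-1$. It follows that
\begin{equation}\label{eq:size}
|\bGa_\nu(\bt)|\ll H^{D-1}\quad\text{for }|\bt|\leq H,
\qquad
\frac{Y_f}{H}\prod_i\Big(\frac{Z_i}{H}\Big)^{\delta_{\nu i}}
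\geq\frac{T_\nu}{\Delta H^D}.
\end{equation}
Let $s$ be the largest value of $\sum_i\delta_{\nu i}$ for $\nu\in I_1$,
let $I_0\subset I_1$ be the set on which it is attained, and put
$m=\#I_0$. Then $Y_f\geq P/\Delta\geq W^{3m}\geq HW^{m+1}$.

Consider tuples $(\lambda_0,\ldots,\lambda_{k'})$ of powers of $2$, with
\begin{equation}\label{eq:lambda}
1\leq\lambda_0\leq\frac{Y_f}{HW^{m+1}},\qquad
1\leq\lambda_i\leq\frac{Z_i}{H}\quad(1\leq i\leq k').
\end{equation}
We pass from $(1,\ldots,1)$ to the largest such tuple by doubling one
entry at a time. We apply Lemma \ref{l:dioph} to the resulting sequence,
with
\[
\xi_\nu=q\alpha_\nu,\qquad
\mu_\nu=\lambda_0\prod_{i\geq1}\lambda_i^{\delta_{\nu i}},
\qquad(\nu\in I_0).
\]

Suppose that alternative (ii) holds. By \eqref{eq:size} the final values
of $\mu_\nu$ are $\gg T_\nu/(\Delta H^DW^{m+1})$, whence
\[
\|q_0q\alpha_\nu\|\ll\Delta H^DW^{2m}/T_\nu,\qquad(\nu\in I_0).
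\]
For large $H$ the left side is therefore at most $\Delta W^{3m}/T_\nu$.
The same bound holds for $\nu\in I$, and $q_0q\leq\Delta W^{3m}$. Thus
\eqref{eq:ind} holds for $I\cup I_0$, with $q_0q$ in place of $q$.

Suppose instead that alternative (i) holds, for certain $\ell$, $\bb$
and $\lambda_0,\ldots,\lambda_{k'}$. Write
$\lambda\bt=(\lambda_1\bt_1,\ldots,\lambda_{k'}\bt_{k'})$. Since
$\lambda_iH\leq Z_i$, averaging over translates produces an integer
vector $\bu_0$ for which
\begin{equation}\label{eq:translate}
\#\{\bt\in\ZZ^M\cap[0,H)^M:\ \bu_0+\lambda\bt\in\cA'\}
\gg H^M\dens(\cA).
\end{equation}
For these $\bt$ we find from \eqref{eq:lambda} that
\[
\|\ell\lambda_0\bga(\bu_0+\lambda\bt)\|\leq\ell\lambda_0H/Y_f\ll W^{-1}.
\]
On the other hand there is a polynomial identity
\[
\ell\lambda_0\bga(\bu_0+\lambda\bt)
=\sum_{\nu\in I_0}\ell\mu_\nu\xi_\nu\bGa_\nu(\bt)+\bg(\bt),
\]
in which $\bg$ has real coefficients and degree less than $s$. Put
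$\bG=\sum_{\nu\in I_0}b_\nu\bGa_\nu$. Then \eqref{eq:size} gives
$\|\bG(\bt)/p+\bg(\bt)\|\ll H^{D-1}/W$. By \eqref{eq:W} we deduce, for
large $H$, that
\[
\|\bG(\bt)/p+\bg(\bt)\|\leq H^{-18D\sigma}.
\]

We claim that the zero locus of $\bG$ over $\overline{\FF}_p$ has
codimension at least $r$. On the diagonal $\h_1=\cdots=\h_{f-1}=\y$ we
have
\[
\bG=(f-1)!\sum_{\nu\in I_0}b_\nu\nabla_{\y}F_\nu^*(\y,\z).
\]
Since $p>f$ and $\bb$ is non-zero modulo $p$, the zeros of this
expression lie in $V^*(\x_J)$. For $f=1$ this proves the claim directly.
For $f\geq2$ we note that the zero locus is a cone, whose codimension is
at least that of its section by a linear subspace, measured in that
subspace. So the claim follows from our choice of $p$.

Theorem \ref{t:bezout} now shows that the left side of
\eqref{eq:translate} is $O(H^{M-r/\sigma})$. Hence
$\dens(\cA)\ll H^{-r/\sigma}$, which gives \eqref{eq:saving}.
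\end{proof}

Now let $1\leq\Delta\leq P$ and $\bal\in\minor(\Delta)$. We take $H$ to
be the largest integer with $H^{3RK}\leq\Delta$. Then Lemma \ref{l:step}
yields $S(\bal)\ll\cP\Delta^{-\eta}$, with
\[
\eta=\frac{r}{3\cdot2^{E-1}RK\sigma}.
\]
(If $H$ is bounded then so is $\Delta$, and the estimate is trivial.)
Since $\log^2(37D)\leq14D$, we have $\sigma^2\leq18144D^3$. Thus
\eqref{eq:r} and \eqref{eq:W} show that
\[
\eta\geq\frac{3200000}{57\cdot18144}\,DR\geq3DR\geq DR+2.
\]
By \eqref{eq:meas}, the set $\major(2\Delta')\setminus\major(\Delta')$
contributes $O(\cP/(T\Delta'))$ to the integral of $|S(\bal)|$, for any
$\Delta'\in[1,P]$. The set $\minor(P)$ contributes $O(\cP P^{-DR-2})$,
which is $O(\cP/(TP))$. We sum over dyadic values of $\Delta'$, and use
the trivial bound on $\major(1)$, to reach the following conclusion.

\begin{lemma}\label{l:minor}
The estimate \eqref{eq:minor} holds in both Case I and Case II.
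Moreover $\int|S(\bal)|\dd\bal\ll\cP/T$.
\end{lemma}

\section{Major arc contribution}\label{s:major}

Since \eqref{eq:minor} involves no powers of $\log P$, we can work with a
fixed value of $\Delta$ and let $\min_jP_j$ tend to infinity. The set
$\major(\Delta)$ is then a disjoint union of boxes
\[
\alpha_\nu=\frac{a_\nu}q+\frac{\gamma_\nu}{T_\nu},\qquad
|\bga|\leq\Delta/q,
\]
one for each $q\leq\Delta$ and each $\ba$ modulo $q$ with
$\gcd(q,\ba)=1$. Define
\[
S_{\ba,q}=q^{-N}\sum_{\x\bmod q}e\big(\ba\cdot\bF(\x)/q\big),\qquad
I(\bga)=\int_{\RR^N}\omega(\x)e\big(\bga\cdot\bF(\x)\big)\dd\x.
\]
The condition $\z\in\cZ$ removes only the points on a fixed proper closed
subset, of which there are $o(\cP)$. Splitting into residue classes
modulo $q$ and comparing with Riemann sums, we obtain
\[
S(\bal)=\big(S_{\ba,q}I(\bga)+o(1)\big)\cP,
\]
uniformly on $\major(\Delta)$.

The second part of Lemma \ref{l:minor} now shows, on passing to the
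limit, that
\[
\sum_{q\leq\Delta}\ \sum_{\ba}|S_{\ba,q}|
\int_{|\bga|\leq\Delta/q}|I(\bga)|\dd\bga\ll1,
\]
uniformly in $\Delta$. The term $q=1$ shows that $I$ is integrable.
Taking a weight with $I(\mathbf{0})\neq0$, we see also that
$\sum_{q}\sum_{\ba}|S_{\ba,q}|$ converges. We may therefore put
\[
\mathfrak{S}=\sum_{q=1}^\infty\sum_{\ba}S_{\ba,q},\qquad
\mathfrak{I}(\omega)=\int_{\RR^R}I(\bga)\dd\bga.
\]
We apply \eqref{eq:minor} and then let $\Delta\to\infty$, with the
following outcome.

\begin{lemma}\label{l:asymp}
In both cases we have
$N_\omega=(\mathfrak{S}\,\mathfrak{I}(\omega)+o(1))\cP/T$, as
$\min_jP_j\to\infty$. Moreover $N_\omega\ll\cP/T$ for all admissible
$P_1,\ldots,P_k$.
\end{lemma}

The two factors have their usual meaning, as in \cite[\S\S6--7]{birch}.
The function $I$ is the Fourier transform of the push-forward of
$\omega(\x)\dd\x$ under $\bF$. Since it is integrable, this measure has a
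continuous density, whose value at the origin is $\mathfrak{I}(\omega)$.
In the same way the push-forward of Haar measure on $\ZZ_p^N$ has a
continuous density, with value
\[
\sigma_p=\lim_{l\to\infty}p^{-l(N-R)}
\#\{\x\bmod p^l:\ \bF(\x)\equiv\mathbf{0}\bmod p^l\}
\]
at the origin, and $\mathfrak{S}=\prod_p\sigma_p$ converges absolutely.
By the implicit function theorem $\sigma_p>0$ if there is a non-singular
$p$-adic zero. Likewise $\mathfrak{I}(\omega)>0$ if $\omega\geq0$ is
positive at a non-singular real zero. Case II of Lemma \ref{l:asymp} now
gives Theorem \ref{t:birch}.

\section{Proof of Theorem \ref{t:manin}}\label{s:manin}

We work in Case I, where $\cP/T=\prod_jP_j^{\kappa_j}$. Our hypotheses
are symmetric in the blocks, as is the set $U$. Hence we may always
relabel so that $P_1$ is the largest range. What follows is a simple
form of the hyperbola method of Blomer and Br\"udern \cite{BB}.

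Let $\widetilde X$ be the smooth variety of zeros of $\bF$ with every
$\x_j\neq\mathbf{0}$, and let $\widetilde U$ be the part lying above $U$.
Points of $\widetilde U$ automatically have $\z\in\cZ$. Thus Lemma
\ref{l:asymp}, with a suitable non-negative weight, shows that
\begin{equation}\label{eq:upper}
\#\{\x\in\widetilde U\cap\ZZ^N:\ |\x_j|\leq P_j\}
\ll\prod_jP_j^{\kappa_j},
\end{equation}
for all $P_j\geq1$.

Let $\mu$ be the Leray measure on $\widetilde X(\RR)$. If the support of
$\omega$ avoids the subspaces $\x_j=\mathbf{0}$, then
$\mathfrak{I}(\omega)=\int\omega\dd\mu$. Scaling $\x_j$ by $t>0$
multiplies $\mu$ by $t^{\kappa_j}$. It follows that the region
$|\x|\leq1$ has finite measure, $\sigma_\infty$ say. Moreover, for fixed
$\theta>1$ the shell
\[
\Omega=\{\x\in\widetilde U(\RR):\
\theta^{-1}<|\x_j|^{\kappa_j}\leq1\text{ for all }j\}
\]
has measure $(1-\theta^{-1})^k\sigma_\infty$. Its boundary has measure
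zero, by homogeneity and because $X\setminus U$ is a proper closed
subset. We may therefore approximate $\Omega$ from above and below by
smooth weights. By Lemma \ref{l:asymp} the number of $\x\in\ZZ^N$ with
$(\x_j/P_j)_j\in\Omega$ is
\[
\big(\mathfrak{S}\sigma_\infty(1-\theta^{-1})^k+o(1)\big)
\prod_jP_j^{\kappa_j},
\]
as $\min_jP_j\to\infty$.

For a vector $\bi$ of non-negative integers, let $A(\bi)$ count the
$\x\in\widetilde U\cap\ZZ^N$ for which every $\x_j$ is primitive and
$\theta^{i_j-1}<|\x_j|^{\kappa_j}\leq\theta^{i_j}$. We take
$P_j=\theta^{i_j/\kappa_j}$ and use M\"obius inversion in each block.
Since $\kappa_j\geq2$, the bound \eqref{eq:upper} allows us to apply
dominated convergence. We find that $A(\bi)\ll\theta^{|\bi|}$ for all
$\bi$, and that
\[
A(\bi)=\big(C(1-\theta^{-1})^k+o(1)\big)\theta^{|\bi|},\qquad
C=\frac{\mathfrak{S}\sigma_\infty}{\zeta(\kappa_1)\cdots\zeta(\kappa_k)},
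\]
as $\min_ji_j\to\infty$. Among the vectors with $|\bi|=l$, the proportion
having an entry below any fixed bound tends to zero as $l\to\infty$.
Hence
\[
\sum_{|\bi|\leq l}A(\bi)
=(C+o(1))(1-\theta^{-1})^{k-1}\frac{\theta^ll^{k-1}}{(k-1)!}.
\]
Each rational point has $2^k$ primitive representatives. So $2^kN_U(B)$
lies between the values of this sum at $l=\lfloor\log B/\log\theta\rfloor$
and at $l+k$. Letting $B\to\infty$ and then $\theta\to1$, we obtain the
asymptotic formula of the theorem, with
\begin{equation}\label{eq:cX}
c_X=\frac{\sigma_\infty}{2^k(k-1)!}\prod_p
\Big(\sigma_p\prod_{j=1}^k(1-p^{-\kappa_j})\Big).
\end{equation}
Since $X$ is non-singular, this is positive when $X$ has points in every
completion of $\QQ$.

It remains to compare \eqref{eq:cX} with Peyre's prediction. The
calculation is that of \cite[\S5]{peyre} and \cite[\S3]{sch2}. By the
Lefschetz theorem the geometric Picard group of $X$ is freely generated
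by the $k$ hyperplane classes, and the geometric Brauer group vanishes.
Thus $\beta(X)=1$, there is no Brauer--Manin obstruction, and the
convergence factors are $(1-p^{-1})^k$. Restricting to general fibres of
the projections which forget one block, we see that the hyperplane
classes generate the effective cone. The anticanonical class is
$(\kappa_1,\ldots,\kappa_k)$, whence
\[
\alpha(X)=\frac1{(k-1)!\,\kappa_1\cdots\kappa_k}.
\]
The local Tamagawa measures are the quotients of the Leray measures on
$\widetilde X$ by the scaling action of $\mathbb{G}_m^k$. By homogeneity
the $p$-adic zeros with every $\x_j$ primitive have Leray measure
$\sigma_p\prod_j(1-p^{-\kappa_j})$. The total masses of $X(\QQ_p)$ and
$X(\RR)$ are therefore
\[
(1-p^{-1})^{-k}\sigma_p\prod_j(1-p^{-\kappa_j})
\qquad\text{and}\qquad
2^{-k}\kappa_1\cdots\kappa_k\,\sigma_\infty.
\]
Multiplying these by the convergence factors and by $\alpha(X)$ gives
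\eqref{eq:cX}, and Theorem \ref{t:manin} follows.

\end{document}
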